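# The uniqueness threshold for stochastic porous media equations driven by space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the equation $\partial_tu=\partial_x^2(|u|^{m-1}u)+\sigma(u)\dot W$ on an interval, we show that the critical Hölder exponent of $\sigma$ for pathwise uniqueness is $(m+2)/4$. For $\sigma(u)=u$, pathwise uniqueness holds if and only if $m\le2$; for $m>2$ a nonzero solution starts from zero. This answers a question of Dareiotis, Gerencsér and Gess. We also prove strong well-posedness on any finite measure space with a Dirichlet operator of spectral dimension $d\in[1,2)$, for Hölder exponents above $1/2+md/4$.

## 1. Introduction

Let $W$ be a cylindrical Wiener process on $L^2(E,\mu)$, and write $u^{[m]}=|u|^{m-1}u$ for $m\ge1$. We study

$$du=L\Psi(u)\,dt+\sigma(x,u)\,dW \tag{1}$$

and its model case

$$du=\partial_x^2u^{[m]}\,dt+\sigma(x,u)\,dW\quad\text{on }(0,1),\text{ with Dirichlet conditions.} \tag{2}$$

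### Previous results

Röckner, Wu and Xie [RWX1, RWX2] solved stochastic porous media equations on general measure spaces when the noise coefficient is Lipschitz in the dual norm of the Dirichlet space. For pointwise coefficients, this hypothesis is known essentially only for affine $\sigma$ and spatially regular noise. The entropy theory of [DGG1] allows nonlinear $\sigma$ on the torus, but also needs spatially regular noise.

For white noise and $m>1$, Dareiotis, Gerencsér and Gess [DGG2] proved weak existence for (2). They obtained uniqueness when $\sigma$ is a Lipschitz function of $u^{[(m+1)/2]}$ with a restricted Lipschitz constant. This excludes $\sigma(u)=u$. They wrote that it is "reasonable to expect strong uniqueness when $\sigma$ is, say, Lipschitz continuous, which remains an open question."

For the heat equation ($m=1$, on $\mathbb R$) with $\gamma$-Hölder $\sigma$, pathwise uniqueness holds for $\gamma>3/4$ [MP] and for $\gamma=3/4$ [LXY], and can fail for $\gamma<3/4$ [MMP]. These proofs use the linearity of the diffusion.

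### Setting

Let $\mu$ be a finite measure with $L^2=L^2(\mu)$ separable. Let $L$ be the self-adjoint generator of a sub-Markovian semigroup $P_t$, with Dirichlet form $(\mathcal E,\mathcal F)$, and put $H=\mathcal F^*$. We assume that, for some $d\in[1,2)$,

$$\|\chi\|_\infty^2\le C_0\lambda^{d/2-1}\big(\mathcal E(\chi)+\lambda\|\chi\|_2^2\big)\qquad(\chi\in\mathcal F,\ \lambda\ge1). \tag{S}$$

This follows from $\|P_t\|_{1\to\infty}\le Ct^{-d/2}$ for $t\le1$, because $\|(\lambda-L)^{-1/2}\|_{2\to\infty}^2=\|(\lambda-L)^{-1}\|_{1\to\infty}$. Examples are (2), with $d=1$; the operator $-(-\Delta)^\beta$ on an interval, with $\beta\in(1/2,1)$ and $d=1/\beta$; and the Laplacian on the Sierpiński gasket, with $d=\log9/\log5$ [BP].

Fix $T>0$, $m\ge1$ and $u_0\in L^2$. A *solution* of (1) is an adapted process

$$u\in L^2(\Omega;C([0,T];H))\cap L^{m+1}(\Omega\times[0,T]\times E)$$

such that almost surely, for all $t$ and all $\chi\in D(L)$ with $L\chi\in L^{m+1}$,

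$$\langle u_t,\chi\rangle=\langle u_0,\chi\rangle+\int_0^t\langle\Psi(u),L\chi\rangle\,dt'+\Big\langle\int_0^t\sigma(u)\,dW,\chi\Big\rangle .$$

No entropy condition is imposed. For (2) with $\sigma$ of linear growth, this agrees with the notion in [DGG2], since the moment bounds are automatic by Lemma 2.

### Results

**Theorem 1 (general spaces).** Assume (S). Let $\Psi$ be nondecreasing, with $|\Psi(u)-\Psi(v)|\le K(1+|u|+|v|)^{m-1}|u-v|$. Let $\sigma$ be measurable, with $\sigma(\cdot,0)$ bounded. Suppose that for some $s\in(d/2,1)$,

$$|\sigma(x,u)-\sigma(x,v)|^2\le K|u-v|\big(|\Psi(u)-\Psi(v)|^s+|\Psi(u)-\Psi(v)|\big). \tag{3}$$

Then any two solutions of (1) with the same noise satisfy

$$\mathbb E\|u_t-v_t\|_1\le\|u_0-v_0\|_1\quad\text{for a.e. }t. \tag{4}$$

In particular, pathwise uniqueness holds. If also $\Psi(u)=u^{[m]}$ and $\sigma(x,\cdot)$ is uniformly continuous, uniformly in $x$, then a solution exists on every stochastic basis.

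Since $|u^{[m]}-v^{[m]}|\ge2^{1-m}|u-v|^m$, condition (3) holds for $\Psi(u)=u^{[m]}$ whenever

$$|\sigma(x,u)-\sigma(x,v)|\le K|u-v|^\gamma \tag{5}$$

with $\frac12+\frac{md}4<\gamma\le1$. For equation (2) the condition is $\gamma>(m+2)/4$.

**Theorem 2 (critical exponent).** Let $1\le m\le2$. Assume (5) with $\gamma=(m+2)/4$, and $\sigma(\cdot,0)=0$. Then (4) and pathwise uniqueness hold for (2).

For $m>1$ and continuous $\sigma$, strong existence then follows from the weak existence in [DGG2] and the Yamada–Watanabe theorem [LR, Appendix E].

**Theorem 3 (non-uniqueness).** Let $m\ge1$ and $0<\gamma<(m+2)/4$. Let $\sigma:\mathbb R\to\mathbb R$ be continuous and of at most linear growth, with $\sigma(0)=0$ and $|\sigma(u)|\ge c|u|^\gamma$ near $0$, where $c>0$. Then, on some stochastic basis, (2) has a solution with $u_0=0$ that is nonzero with positive probability. Thus pathwise uniqueness and uniqueness in law both fail.

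**Corollary.** For $m<2$, equation (2) is strongly well posed for every Lipschitz $\sigma$. For $\sigma(u)=u$, pathwise uniqueness holds if and only if $m\le2$.

We do not decide the critical case with $\sigma(\cdot,0)\ne0$, or uniqueness among nonnegative solutions below the threshold. Sharpness is proved only for (2).

### Ideas and credit

As in Yamada–Watanabe [YW], we regularize the $L^1$ norm. The new ingredient is to do so through a vector-valued obstacle problem. A sign property in the spirit of Lewy–Stampacchia [LS] makes the resulting functional almost decreasing under every monotone $\Psi$, while the obstacle controls the Itô correction.

For Theorem 3 we inject equal amounts of positive and negative mass, as in [MMP]. Their branching structure is unavailable here. We instead bound the annihilation of mass by a product of Lyapunov functions.

We use the Krylov–Rozovskii theory in the triple $L^{m+1}\subset H\subset(L^{m+1})^*$. It gives unique solvability for hemicontinuous, monotone, coercive, bounded drifts with $H$-Lipschitz noise. It also gives $H$-continuity and Itô's formula for $\|u\|_H^2$ [LR, Theorems 4.2.4 and 4.2.5].

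## 2. Two preliminary estimates

Let $0<\varepsilon\le\delta$ and $0\le\rho\in L^1$. On $\mathcal F$ define

$$Q(\chi)=\varepsilon\mathcal E(\chi)+\int(\delta+\rho)\chi^2 .$$

Its *Green diagonal* is $g=\sum_i\chi_i^2$, where $(\chi_i)$ is a $Q$-orthonormal basis. Equivalently, $g$ is the essential supremum of the family $\{\chi^2:Q(\chi)\le1\}$. Hence (S) gives

$$g\le C_0\varepsilon^{-d/2}\delta^{d/2-1}. \tag{6}$$

In particular $\int g<\infty$, so $Q$ and $L$ have discrete spectrum. Let $(e_i)$ be an orthonormal basis of eigenfunctions of $L$; each is bounded. By Parseval's identity, the dual norm of $Q$ satisfies

$$\sum_i\|he_i\|_{Q^*}^2=\int gh^2\qquad(h\in L^2). \tag{7}$$

Thus multiplication by $h$ is Hilbert–Schmidt from $L^2$ to $H$.

**Lemma 1.** For $s\in(d/2,1)$ and $p=1/(1-s)$,

$$\|g\|_{L^p(\rho\mu)}\le C\varepsilon^{-d/2}\delta^{d/2-s},$$

with $C$ independent of $\varepsilon,\delta,\rho$.

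*Proof.* Dividing $Q$ by $\varepsilon$, we may assume $\varepsilon=1$. We split the spectrum, as in [R]. Let $(\lambda_i,\varphi_i)$ be the $L^2$-normalized eigenpairs of $Q$. Applying (6) to $Q+\lambda\|\cdot\|_2^2$ gives

$$\sum_i\frac{\varphi_i^2}{\lambda_i+\lambda}\le C_0\lambda^{d/2-1}\qquad(\lambda>0).$$

Consequently at most $C\lambda^{d/2}$ eigenvalues are $\le\lambda$, and

$$g\le2C_0\lambda^{d/2-1}+\sum_{\lambda_i\le\lambda}\varphi_i^2/\lambda_i .$$

Since $\int\rho\varphi_i^2\le\lambda_i$, Markov's inequality gives $(\rho\mu)(g>3C_0\lambda^{d/2-1})\le C\lambda$. That is, $(\rho\mu)(g>y)\le Cy^{-2/(2-d)}$. Integrate against $py^{p-1}dy$ up to the bound (6), noting that $p>2/(2-d)$. ∎

Write $R_\lambda=(1-\lambda L)^{-1}$. Let $\Pi_\lambda$ be the spectral projection of $-L$ onto $[0,1/\lambda]$.

**Lemma 2.** Suppose $u$ has paths in $C([0,T];H)\cap L^{m+1}([0,T]\times E)$ and

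$$du=(Lu^{[m]}+f)\,dt+h\,dW,\qquad |f|\le1,\quad\|h\|_2\le K(1+\|u\|_2).$$

Then for every $k\ge1$ and $\lambda\in(0,1]$,

$$\mathbb E\sup_t\|u\|_H^k+\mathbb E\int_0^T\|u\|_{m+1}^{m+1}\le C_k,\qquad \mathbb E\int_0^T\|u-\Pi_\lambda u\|_2^{m+1}\le C\lambda^{1-d/2}.$$

The constants depend on $(E,\mu,L)$ only through $d,C_0,\mu(E)$.

*Proof.* Put $Y=\langle u,R_\lambda u\rangle$ and $D=\|u-R_\lambda u\|_{m+1}^{m+1}$. Since $R_\lambda$ contracts $L^{m+1}$, the inequality

$$|b|^{m+1}\ge|a|^{m+1}+(m+1)a^{[m]}(b-a)+c|b-a|^{m+1}$$

gives $\langle u^{[m]},u-R_\lambda u\rangle\ge cD$. By (S), $\|R_\lambda u\|_\infty^2\le C\lambda^{-d/2}Y$. Itô's formula, (6) and (7) now give

$$dY\le\big[-c\lambda^{-1}D+C\lambda^{-d/2}(1+\|u\|_2^2)\big]dt+dM, \tag{8}$$

where $d[M]\le C\lambda^{-d/2}Y(1+\|u\|_2^2)\,dt$.

We have $\|u\|_2^2\le C(1+Y+D)$ and $d<2$. So for a small fixed $\lambda=\lambda(k)$, the drift of $(1+Y)^k$ is at most $C(1+Y)^k-D$. Localization and the maximal inequality for supermartingales give the first bound. For the second, take expectations in (8) and use $\|u-\Pi_\lambda u\|_2\le2\|u-R_\lambda u\|_2$. ∎

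## 3. Obstacle functionals

Fix positive weights $c_0,\dots,c_N$ with sum $1$, and numbers $0<\varepsilon_j\le\delta_j$. Give $\mathbb R^{N+1}$ the inner product $a\cdot b=\sum c_ja_jb_j$, with norm $|\cdot|$. Fix a centre $o$ with $|o|\le1$; it will be $0$ except in Lemma 6. Put $Q_j=\varepsilon_j\mathcal E+\delta_j\|\cdot\|_2^2$. For $w\in H$ define

$$V(w)=\max\Big\{\sum_jc_j\big(\langle w,\psi_j\rangle-\tfrac12Q_j(\psi_j)\big):\ \psi\in\mathcal F^{N+1},\ |\psi-o|\le1\text{ a.e.}\Big\}.$$

Let $\psi$ denote the maximizer, and set $\hat\psi=\psi-o$ and $\phi=\sum c_j\psi_j$. The objective is strongly concave. Hence $V$ is convex and differentiable, with Lipschitz derivative $w\mapsto\phi$ from $H$ to $\mathcal F$.

Clearly $0\le V(w)\le(1+|o|)\|w\|_1$. If $o=0$ and all $\delta_j\le\eta$, then

$$V(w)\ge|\langle w,\chi\rangle|-\eta\big(\mathcal E(\chi)+\|\chi\|_2^2\big)\qquad(\chi\in\mathcal F,\ |\chi|\le1). \tag{9}$$

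In that case $V(w)\to\|w\|_1$ as $\eta\to0$, for each $w\in L^2$: take $\chi=R_\lambda\operatorname{sgn}w$ with $\lambda$ small.

In this section constants may depend on the parameters of $V$.

**Lemma 3.** If $w\in L^2$, then $\psi_j\in D(L)$, and there is a function $\rho\ge0$ such that

$$w=(\delta_j-\varepsilon_jL)\psi_j+\rho\hat\psi_j\qquad(0\le j\le N). \tag{10}$$

On $\{\rho>0\}$ we have $|\hat\psi|=1$ and $\hat\psi\cdot L\psi\le0$. Moreover $\rho+|L\psi|\le C(1+|w|)$.

*Proof.* We follow the resolvent method of [BS]. The constraint ball contains $0$ and $R_\lambda$ is sub-Markovian, so $R_\lambda$ preserves the constraint. Test the variational inequality with $R_\lambda\psi=\psi+\lambda LR_\lambda\psi$. Since $\mathcal E(\psi_j,-LR_\lambda\psi_j)\ge\|LR_\lambda\psi_j\|_2^2$, we obtain

$$\sum c_j\varepsilon_j\|LR_\lambda\psi_j\|_2^2\le\|w\|_2\sum c_j\|LR_\lambda\psi_j\|_2 .$$

Letting $\lambda\to0$ shows $\psi_j\in D(L)$.

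Put $n_j=w-(\delta_j-\varepsilon_jL)\psi_j$. Then $\int n\cdot(\chi-\psi)\le0$ for admissible $\chi$. Approximation by $R_\lambda\chi$ extends this to every measurable $\chi$ with values in the ball. Choosing $\chi=o+n/|n|$ where $n\ne0$ gives $n=\rho\hat\psi$, with $\rho=|n|$ and $|\hat\psi|=1$ on $\{\rho>0\}$.

On that set $\hat\psi\cdot(R_\lambda\psi-\psi)\le0$. Dividing by $\lambda$ and letting $\lambda\to0$ gives $\hat\psi\cdot L\psi\le0$. Substituting (10) into this inequality yields $\rho\le C(1+|w|)$, and (10) then bounds $L\psi$. ∎

Let $g_j$ be the Green diagonal of the form $\chi\mapsto Q_j(\chi)+\int\rho\chi^2$, and let $\|\cdot\|_{(j)}$ be its dual norm. Define pointwise

$$\Gamma=\inf_{b\in\mathbb R}\sum_jc_jg_j\,(1-b\rho\hat\psi_j)^2. \tag{11}$$

For $N=0$ this is $\Gamma=g_0\mathbf 1_{\{\rho=0\}}$.

**Lemma 4 (Itô inequality).** There is a Borel function $I$ on $L^2\times L^2$ such that $0\le I(w,h)\le\frac12\int\Gamma h^2$ and the following holds. Suppose $w$ has the regularity of a solution and

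$$dw=(Lz+f)\,dt+h\,dW,$$

with progressive $z\in L^{(m+1)/m}$, $f\in L^1$ and $h\in L^2$ on $\Omega\times[0,T]\times E$. Then

$$\mathbb EV(w_t)\le V(w_0)+\mathbb E\int_0^t\big(\langle z,L\phi\rangle+I(w,h)+2\|f\|_1\big)\,dt'.$$

*Proof.* Put $\mathcal R(w,k)=V(w+k)-V(w)-\langle k,\phi\rangle\ge0$. Then

$$|\mathcal R(w,k)-\mathcal R(w,k')|\le C\|k-k'\|_H(\|k\|_H+\|k'\|_H). \tag{12}$$

The function $q_w(k)=\limsup_nn\mathcal R(w,k/\sqrt n)$ satisfies the same bound. With independent standard Gaussians $\xi_i$, define

$$I(w,h)=\mathbb E\,q_w\Big(\sum_i\xi_ihe_i\Big).$$

*The bound on $I$.* Let $b$, $b\rho$ and $k$ be bounded functions. For small $t>0$ put $\rho_t=(1+tbk)\rho\ge0$. If $\psi+\chi$ is admissible, then

$$-\int\rho_t\big(\hat\psi\cdot\chi+\tfrac12|\chi|^2\big)\ge0 .$$

Add this quantity to the objective defining $V(w+tk)$ and use (10). The result is

$$\mathcal R(w,tk)\le\sup_\chi\sum_jc_j\Big(t\langle k(1-b\rho\hat\psi_j),\chi_j\rangle-\tfrac12Q_j(\chi_j)-\tfrac12\int\rho_t\chi_j^2\Big).$$

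Since $\rho_t\ge(1-Ct)\rho$, it follows that

$$q_w(k)\le\tfrac12\sum_jc_j\|k(1-b\rho\hat\psi_j)\|_{(j)}^2 .$$

By continuity this holds for all $k\in L^2$. Apply it to partial sums of $\sum\xi_ihe_i$ and use (7):

$$I(w,h)\le\tfrac12\int h^2\sum_jc_jg_j(1-b\rho\hat\psi_j)^2 .$$

On $\{\rho\le n\}$ choose $b$ optimally among $0$ and the first $n$ rationals, and put $b=0$ elsewhere. Dominated convergence gives $I\le\frac12\int\Gamma h^2$.

*The inequality.* Let $\tau=1/n$ and $\Delta M=\int_t^{t+\tau}h\,dW$. By convexity and $|\phi|\le2$,

$$V(w_{t+\tau})-V(w_t)\le\int_t^{t+\tau}\big(\langle z,L\phi_{t+\tau}\rangle+2\|f\|_1\big)dt'+\langle\Delta M,\phi_t\rangle+\mathcal R(w_t,\Delta M).$$

Take expectations, divide by $\tau$, integrate over $t\in[0,t_1]$ with $t_1<T$, and let $n\to\infty$.

The left side tends to $\mathbb EV(w_{t_1})-V(w_0)$. The first term on the right converges by continuity of translations, since $L\phi\in L^{m+1}(\Omega\times[0,T]\times E)$ by Lemma 3. The second has mean zero.

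In the third, (12) and the Itô isometry allow us to replace $\Delta M$ by $h_t(W_{t+\tau}-W_t)$. The total error tends to zero, by continuity of translations of $h$ in $L^2$. Conditionally on the past, this increment has the law of $\sqrt\tau\sum\xi_ih_te_i$. The reverse Fatou lemma, justified by (12), bounds the upper limit by $\mathbb E\int_0^{t_1}I(w,h)$. The case $t_1=T$ follows by continuity. ∎

## 4. Proof of Theorem 1

**Proposition 5.** Fix $s\in(d/2,1)$, $K>0$ and $\eta\in(0,1)$. There is a functional $V$, with $o=0$ and all $\delta_j\le\eta$, such that

$$\langle z,L\phi\rangle+\int\Gamma h^2\le\eta\,(1+\|a\|_1+\|w\|_1)$$

whenever $w\in L^{m+1}$, $0\le a\in L^1$, $z=aw\in L^{(m+1)/m}$ and $h^2\le K(|w||z|^s+wz)$.

*Proof.* For $\varepsilon\le\eta$ and $N$ to be chosen, take

$$\varepsilon_j=2^{-j}\varepsilon,\qquad\delta_j=\sqrt{\eta\varepsilon_j},\qquad c_j=2^{-js}\Big/\sum_{i=0}^N2^{-is}.$$

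Constants below may depend on $\eta$, but not on $\varepsilon$ or $N$. Since $z=h=0$ where $w=0$, we work on $\{w\ne0\}$. Set $p=1/(1-s)$ and

$$y_j=w-\rho\psi_j,\qquad D=\sum_j\frac{c_jy_j^2}{\varepsilon_j},\qquad X=\frac{\varepsilon D}{w^2},\qquad\bar g=\sum_jc_jg_j .$$

*Step 1: the drift.* By Lemma 3, $\rho\,\psi\cdot L\psi\le0$ and $L\psi_j=(\delta_j\psi_j-y_j)/\varepsilon_j$. Hence

$$wL\phi\le\sum_jc_jy_jL\psi_j\le-\tfrac12D+\tfrac\eta2|\psi|^2 .$$

Multiplying by $a$ gives

$$zL\phi\le-\tfrac12aD+\tfrac\eta2a. \tag{13}$$

*Step 2: the Itô term.* The function $\varepsilon_jg_j$ is the Green diagonal of $\mathcal E$ with potential $(\delta_j+\rho)/\varepsilon_j$. This potential increases with $j$, so $\varepsilon_jg_j\le\varepsilon g_0$. The choices $b=0$ and $b=1/w$ in (11) therefore give

$$\Gamma\le\min(\bar g,\,g_0X)\le C\bar g\min(1,X).$$

Where $h^2\le2Kwz$, we get $\Gamma h^2\le2K\varepsilon g_0\,aD$. This is at most $\frac12aD$ for small $\varepsilon$, since $\varepsilon g_0\le C\varepsilon^{(2-d)/4}$ by (6).

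Elsewhere $h^2\le2K|w|^{1-s}(wz)^s$. We may assume $X>0$, so that $wz=\varepsilon aD/X$. Then

$$\Gamma h^2\le C\varepsilon^s\bar g\,(aD)^s\,|w|^{1-s}\min(1,X^{-s}).$$

By Young's inequality, in both cases

$$\Gamma h^2\le\tfrac12aD+C(\varepsilon^s\bar g)^p\,|w|\min(1,X^{-sp}). \tag{14}$$

*Step 3: comparing $w$ with $\rho$.* We claim that

$$|w|\min(1,X^{-sp})\le C\big(\rho+2^{-Ns}|w|\big). \tag{15}$$

This is clear if $|w|\le2c_0^{-1/2}\rho$. Otherwise let $j\le N$ be the largest index with $|w|>2c_j^{-1/2}\rho$. Since $|\psi_j|\le c_j^{-1/2}$, we have $|y_j|\ge|w|/2$. Thus $X\ge c\,2^{j(1-s)}$ and $X^{-sp}\le C2^{-js}$. If $j=N$, this proves (15). If $j<N$, maximality gives $|w|\le C2^{js/2}\rho$, and (15) again follows.

*Step 4: integration.* Put $\vartheta=(s-d/2)/2>0$. Since $\varepsilon^sc_j\le\varepsilon_j^s$, Lemma 1 and (6) give

$$\|\varepsilon^s\bar g\|_{L^p(\rho\mu)}\le C\sum_j\varepsilon_j^\vartheta\le C\varepsilon^\vartheta,\qquad\|\varepsilon^s\bar g\|_\infty\le C\sum_j\varepsilon_j^{-(1-s)/2}\le C\varepsilon_N^{-1/(2p)}.$$

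Combining these with (13)–(15),

$$\langle z,L\phi\rangle+\int\Gamma h^2\le\tfrac\eta2\|a\|_1+C\varepsilon^{p\vartheta}+C\varepsilon^{-1/2}2^{-N(s-1/2)}\|w\|_1 .$$

Since $s>1/2$, it suffices to choose $\varepsilon$ small and then $N$ large. ∎

**Uniqueness.** Take $w=u-v$, $z=\Psi(u)-\Psi(v)$ and $h=\sigma(u)-\sigma(v)$. Then $z=aw$ with $0\le a\le K(1+|u|+|v|)^{m-1}$. Lemma 4 and Proposition 5 give

$$\mathbb EV(w_t)\le\|w_0\|_1+C\eta,$$

with $C$ independent of $\eta$. Letting $\eta\to0$ and using Fatou's lemma proves (4).

**Existence.** Let $L_n=L-1/n$, which satisfies (S) with the same constant. Mollifying in $u$ gives Lipschitz coefficients $\sigma_n\to\sigma$ uniformly. Consider

$$du_n=L_nu_n^{[m]}\,dt+\sigma_n(R_{1/n}u_n)\,dW,\qquad u_n(0)=u_0 .$$

Give $H$ the inner product $\langle\cdot,(-L_n)^{-1}\cdot\rangle$. The drift then acts on $v\in L^{m+1}$ as $-\int u_n^{[m]}v$, and the noise is $H$-Lipschitz by (7). So the Krylov–Rozovskii theorem provides $u_n$.

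Lemma 2 holds uniformly in $n$. In particular $u_n-R_{1/n}u_n\to0$ in $L^2(\Omega\times[0,T]\times E)$. Thus $w=u_n-u_l$ satisfies

$$dw=\big(L(u_n^{[m]}-u_l^{[m]})+f\big)\,dt+\big(\sigma(u_n)-\sigma(u_l)+h_0\big)\,dW,$$

where $f\to0$ in $L^1$ and $h_0\to0$ in $L^2$ as $n,l\to\infty$.

For fixed $\eta$, the function $\Gamma$ is bounded by a constant. Lemma 4 and Proposition 5 therefore give

$$\limsup_{n,l\to\infty}\ \sup_t\mathbb EV(w_t)\le C\eta .$$

By (9), $\sup_t\mathbb E|\langle w_t,e_i\rangle|\to0$ for every $i$. The moment and tail bounds of Lemma 2 now show that $u_n$ converges to some $u$ in $L^2(\Omega\times[0,T]\times E)$.

The noise coefficients converge to $\sigma(u)$ in $L^2$, and $u_n^{[m]}\rightharpoonup u^{[m]}$ in $L^{(m+1)/m}$. Hence $u$ satisfies the equation for a.e. $(\omega,t)$. Its continuous version from [LR, Theorem 4.2.5] is a solution. ∎

## 5. Proof of Theorem 2

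Here $L=\partial_x^2$ and $d=1$. We write $\iint$ for integration over $[0,T]\times(0,1)$.

We use functionals with $N=0$ and $\varepsilon_0=\delta_0\ell^2$, where $\ell\le1$. Put $D=\{\rho=0\}$. By (6), $\Gamma\le C(\delta_0\ell)^{-1}\mathbf 1_D$. Outside $D$ the $H^2$ function $\psi$ takes only two values, so $\psi'=\psi''=0$ a.e. there.

We first prove a sharp regularity estimate for a single solution.

**Lemma 6.** Let $u$ solve (2) under the assumptions of Theorem 2. There are $\kappa\in(0,1)$ and $C$ with the following property. For $r\in(0,1)$, put $\ell=\kappa r^{m/2}$ and $n=(|u|/r)^{m/4}$. Then there is a measurable $H_0^1$-valued process $Y\ge0$ with

$$\mathbb E\iint\big(|Y-n|^3+\ell^2|Y'|^2\big)\le C .$$

*Proof.* It suffices to treat $n=(u^+/r)^{m/4}$, apply the same argument to $-u$, and add. For $k\ge1$ set

$$\tau_k=rk^{4/m},\qquad\delta_k=\tfrac12(\tau_{k+1}-\tau_k)\asymp rk^{4/m-1}.$$

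Use the functional with $o=1$ and parameters $\delta_k,\ \delta_k\ell^2$ at $w=u-\tau_k$. Denote its maximizer by $\psi_k\in[0,2]$ and its set $D$ by $D_k$. Put

$$U_k=\tau_k+\delta_k\psi_k,\qquad X_k=-\ell^2\psi_k'' .$$

By (10), $u-U_k=\delta_kX_k$ on $D_k$. Outside $D_k$, either $\psi_k=2$ and $u>\tau_{k+1}$, or $\psi_k=0$ and $u<\tau_k$.

Since $\psi_k\ge0$ vanishes at the endpoints, integration by parts gives $\int U_k^m\psi_k''\le0$. Hence

$$\langle u^{[m]},\psi_k''\rangle\le\int(u^{[m]}-U_k^m)\psi_k''\le-c\,\ell^{-2}\delta_k\tau_k^{m-1}\int X_k^2 .$$

On $D_k$ we have $\sigma(u)^2\le C|u|^{1+m/2}\le C\tau_k^{1+m/2}(1+X_k^2)$. Also

$$\delta_k\tau_k^{m-1}\asymp r^mk^3,\qquad\delta_k^2\tau_k^{m-1}\asymp r^{m/2}\tau_k^{1+m/2}.$$

Lemma 4, together with $V\ge0$ and $V(w_0)\le2\|u_0\|_1$, therefore gives

$$\mathbb E\iint X_k^2\le Ck^{-3}+C\kappa\,\mathbb E\iint(\mathbf 1_{D_k}+X_k^2), \tag{16}$$

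with $C$ independent of $\kappa,r,k$. These integrals are finite by Lemma 3.

Next, $|n^{4/m}-k^{4/m}|\ge|n-k|k^{4/m-1}$. Thus $|n-k|\le C(1+|X_k|)$ on $D_k$, and so

$$\mathbf 1_{D_k}\le X_k^2+\mathbf 1_{\{|n-k|\le2C\}} .$$

The last indicators have bounded sum over $k$. Fixing $\kappa$ small and summing (16), we get

$$\mathbb E\iint\sum_k(\mathbf 1_{D_k}+X_k^2)\le C .$$

Let $M=\sum_k\mathbf 1_{D_k}$. Since the indices $k$ are distinct integers,

$$M^3\le C\sum_k(1+|n-k|)^2\mathbf 1_{D_k}\le C\sum_k(\mathbf 1_{D_k}+X_k^2).$$

Set $Y=\frac12\sum_k\psi_k$. Outside $D_k$ we have $\psi_k/2=\mathbf 1_{\{k\le n\}}$, so $|Y-n|\le M+1$. This proves the first bound.

For the second, Hölder's inequality gives

$$\ell^2\Big(\sum_k|\psi_k'|\Big)^2\le M^3+\ell^4\sum_k|\psi_k'|^4 .$$

Finally, $\int|\psi_k'|^4=-3\int\psi_k|\psi_k'|^2\psi_k''$ implies $\ell^4\int|\psi_k'|^4\le36\int X_k^2$. This also shows that the series for $Y$ converges in $H_0^1$. ∎

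*Proof of Theorem 2.* Let $u,v$ be two solutions, and take $r,\ell,n,Y$ from Lemma 6. Fix a large $\Lambda$. Apply the functional with $o=0$ and $\delta_0=r/\Lambda$ to $u-v$. Write

$$u-v=rw,\qquad u^{[m]}-v^{[m]}=r^maw,\qquad y=w-\psi/\Lambda .$$

Here $a=m|\zeta|^{m-1}$ for some $\zeta$ between $u/r$ and $v/r$, and $a\ge c|w|^{m-1}$. By (10), $\psi''=-\Lambda\ell^{-2}y\mathbf 1_D$.

Put $\nu=2(m-1)/m\in[0,1]$ and $B=\sqrt m\,(1+Y)^\nu$. Since $|\psi|\le1$, integration by parts gives $\int B^2\psi\psi''\le\int|B'|^2$. Equivalently,

$$0\le\frac{\ell^2}\Lambda\int|B'|^2+\int_DB^2\psi y .$$

Add this to $\kappa^2$ times the integrand in Lemma 4. Using $w=y+\psi/\Lambda$ and $|B'|\le C|Y'|$, we bound the result by

$$\frac C\Lambda\int\ell^2|Y'|^2+\int_DF,\qquad F=-\Lambda ay^2+(B^2-a)\psi y+C\Lambda|w|^{1+m/2}.$$

Let $e=1+|Y-n|$ and $\Theta=|B-\sqrt a|$. Since $n^\nu=|u/r|^{(m-1)/2}$, we have $\Theta^2\le C(e^{2\nu}+|w|^{m-1})$. Moreover,

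$$|B^2-a||y|\le(2\sqrt a\,\Theta+\Theta^2)|y|\le\tfrac\Lambda2ay^2+\Theta^2\big(3/\Lambda+|w|\big).$$

As $m\le2$, we have $2\nu(m+1)/m\le3$. Young's inequality therefore gives

$$e^{2\nu}|w|\le\Lambda^{1/2}|w|^{m+1}+\Lambda^{-1/4}e^3 .$$

Also $ay^2\ge c|w|^{m+1}$ when $|w|\ge2$. Altogether $F\le C\Lambda^{-1/4}e^3+G(w)$, where

$$G(w)=\Big[C\Lambda|w|^{1+m/2}+C|w|^m+\big(C\Lambda^{1/2}-c\Lambda\mathbf 1_{\{|w|\ge2\}}\big)|w|^{m+1}\Big]^+ .$$

For large $\Lambda$, the function $G$ is bounded, has compact support and vanishes at $0$. Lemmas 4 and 6 give

$$\mathbb EV(u_t-v_t)\le\|u_0-v_0\|_1+C\Lambda^{-1/4}+C\,\mathbb E\iint G\Big(\frac{u-v}r\Big).$$

As $r\to0$, the last term vanishes by bounded convergence. Apply Fatou's lemma and then let $\Lambda\to\infty$. This proves (4). ∎

## 6. Proof of Theorem 3

Notation introduced in this section is local to it. We may assume $\gamma\ge1/2$. The hypothesis $\gamma<(m+2)/4$ allows us to choose $\alpha$ and $q$ with

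$$\max\Big(2\gamma-1,\frac{m-1}2\Big)<\alpha<\frac m2,\qquad q>1+\frac1\alpha,\qquad(q-1)(m-1)\le2 . \tag{17}$$

To see the role of $\alpha$, consider a profile of height $s$ and width $s^\alpha$ over a short time $s$. Noise dominates if $\alpha>2\gamma-1$, and diffusion is negligible if $\alpha<m/2$.

### 6.1 Approximation

Give each point of $\{1/n,\dots,1-1/n\}$ mass $1/n$. Let $\Delta_n$ be the discrete Dirichlet Laplacian. It satisfies (S) with $d=1$, uniformly in $n$, because $\|\chi\|_\infty^2\le2\|\chi\|_2\mathcal E(\chi)^{1/2}$.

Call the numbers $2^{-j}$ dyadic. Let $\theta_n$ be the smallest dyadic number with $\theta_n^\alpha\ge1/n$. Define

$$f(t)=(-1)^{\lfloor t\theta_n^{-1/4}\rfloor},\qquad\sigma_n(u)=\operatorname{sgn}(\sigma(u))\min\big(|\sigma(u)|,\,n|u|^{1/2}\big).$$

Then $\sigma_n\to\sigma$ locally uniformly. Uniformly in $n$ and $u\in\mathbb R$,

$$\sigma_n(u)^2+|u|^{m+1}\ge c|u|^{2\gamma}. \tag{18}$$

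Let $u=u^n$ be a weak solution of the finite system

$$du=(\Delta_nu^{[m]}+f)\,dt+\sigma_n(u)\,dW,\qquad u_0=0,$$

where $W(x)=\sqrt n\,B_x$ for independent Brownian motions $B_x$. A global solution exists, since the coefficients are continuous, $\sigma_n$ has linear growth and $\langle u,\Delta_nu^{[m]}\rangle\le0$.

Because $\sigma_n(u)^2\le n^2|u|$, the occupation formula shows that each coordinate has zero local time at $0$. Put $b^\pm=\Delta_n(u^\pm)^m+f^\pm$ and define the *annihilation rate*

$$\kappa=b^-\mathbf 1_{\{u>0\}}+b^+\mathbf 1_{\{u\le0\}}\ge0 .$$

Tanaka's formula gives

$$du^\pm=\big(\Delta_n(u^\pm)^m+f^\pm-\kappa\big)dt\pm\mathbf 1_{\{\pm u>0\}}\sigma_n(u)\,dW . \tag{19}$$

The same $\kappa$ occurs in both equations, and their martingale parts are orthogonal. We extend $u,f,\kappa$ by zero to negative times.

**Proposition 7.** There are $\epsilon>0$ and $C$ such that the following holds for every sufficiently small dyadic $\theta_*$. With $\tau=T\wedge\inf\{t:\|u_t\|_1\ge\theta_*^{1+\alpha}\}$,

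$$\limsup_{n\to\infty}\ \mathbb E\int_0^\tau\|\kappa\|_1\,dt\le C\theta_*^{\epsilon/4}.$$

*Deduction of Theorem 3.* The functions $e_i=\sqrt2\sin(i\pi x)$, $i<n$, form an orthonormal eigenbasis of $-\Delta_n$. Their eigenvalues lie in $[4i^2,\pi^2i^2]$ and tend to $\pi^2i^2$.

By Lemma 2, the drift and bracket densities of each $\langle u^n,e_i\rangle$ are uniformly integrable on $\Omega\times[0,T]$. So each coefficient is tight in $C[0,T]$. The tail bound in Lemma 2 then makes the step-function extensions of $u^n$ tight in $L^2([0,T]\times(0,1))$.

Take a joint limit point, using Skorokhod's representation. Then $\sigma_n(u^n)\to\sigma(u)$ in $L^2$. The uniform $L^{m+1}$ bound gives $(u^n)^{[m]}\to u^{[m]}$ in $L^1$. Also $\int_0^tf\to0$ uniformly. Hence the processes

$$\langle u_t,e_i\rangle-\int_0^t\langle u^{[m]},e_i''\rangle\,dt'$$

are continuous square-integrable martingales with brackets $\int_0^t\langle\sigma(u)^2,e_ie_j\rangle\,dt'$. By the representation theorem [DZ, Theorem 8.2], they are the coordinates of $\int\sigma(u)\,dW$ for a cylindrical Wiener process on an extended space. By [LR, Theorem 4.2.5], $u$ is a solution of (2) starting from zero.

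Suppose every such solution vanishes. Then $u^n\to0$ in $L^2$ in probability. It follows that $\int_0^T(\|u^n\|_m^m+\|\sigma_n(u^n)\|_2^2)\to0$ in probability. Adding the equations (19) gives

$$d|u|=(\Delta_n|u|^m+1-2\kappa)\,dt+\operatorname{sgn}(u)\sigma_n(u)\,dW .$$

Testing with $1$ yields $\|u_t\|_1\le\|u_{t'}\|_1+t-t'+o(1)$ in probability, uniformly in $t'\le t\le T$. Averaging over $t'$ in a short interval shows that $\sup_{t\le T}\|u_t\|_1\to0$ in probability. In particular $\mathbb P(\tau=T)\to1$.

Testing with $\sin\pi x$ now gives $\int_0^T\langle\kappa,\sin\pi x\rangle\,dt\to T/\pi$ in probability. For small $\theta_*$ this contradicts Proposition 7. ∎

### 6.2 A Lyapunov function on backward cones

Write $\langle\xi\rangle=(1+\xi^2)^{1/2}$ and

$$k_{s,y}(x)=s^{-1-\alpha}\langle\xi\rangle^{-q},\qquad\xi=(x-y)/s^\alpha .$$

Fix $C_1\ge1$ such that

$$k_{s,y}\le C_1k_{s',y'}\quad\text{if }\tfrac14\le s/s'\le4\text{ and }|y-y'|\le(s\wedge s')^\alpha. \tag{20}$$

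Fix an apex $(t_*,y)$. At time $t<t_*$ put $s=t_*-t$, $k=k_{s,y}$ and $\beta(x)=\operatorname{arsinh}\xi$. Define

$$A^\pm=1+\langle u^\pm,k\rangle,\qquad\Phi^\pm=(A^\pm)^2+\frac1{10n^2}\sum_{x,x'}e^{-|\beta(x)-\beta(x')|}(ku^\pm)(x)(ku^\pm)(x').$$

Finally let $Z^\pm=(\Phi^\pm)^{p/2}$, where $p\in\{\frac12,\frac34\}$. The concave power makes the noise dissipative. The corner of the kernel on the diagonal controls high, narrow peaks.

**Lemma 8.** There are $\epsilon\in(0,1)$ and $s_0,c,C>0$, independent of $n$ and of the apex, such that whenever $\theta_n\le s\le s_0$ and $A^\pm\le2C_1s^{-\epsilon}$, the drift of $Z^\pm$ is at most

$$\frac1s\Big[-2\epsilon(Z^\pm-1)+C(f^\pm+s^\epsilon)\Big]-c(A^\pm)^{p-1}\langle\kappa,k\rangle . \tag{21}$$

*Proof.* Put $v=u^\pm$ and drop the signs on $A,\Phi,Z$. We have $A^2\le\Phi\le1.1A^2$. The gradient of $\Phi$ in $v$ is

$$\Phi_v(x)=2Ak(x)+\frac{k(x)}{5n}\sum_{x'}e^{-|\beta(x)-\beta(x')|}(kv)(x'),$$

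so $2Ak\le\Phi_v\le3Ak$. By Itô's formula, the drift of $Z$ is $\frac p2\Phi^{p/2-1}$ times the sum of the four terms below.

*(i) Time dependence.* We compute

$$s\,\partial_tk=\Big(1+\alpha-\frac{\alpha q\xi^2}{1+\xi^2}\Big)k .$$

Since $\alpha q>1+\alpha$, there are $c_1,C_2>0$ such that

$$s\,\partial_tk\le-c_1k+Cs^{-1-\alpha}\mathbf 1_J,\qquad J=\{|\xi|\le C_2\}.$$

The factor $e^{-|\beta(x)-\beta(x')|}$ is nonincreasing in $t$, because $\xi/\langle\xi\rangle$ is increasing in $\xi$. With $Y=s^{-1-\alpha}\langle v,\mathbf 1_J\rangle$, the time derivative thus contributes at most

$$s^{-1}\big[-2c_1A(A-1)+CAY\big].$$

*(ii) Source and annihilation.* Since $s^\alpha\ge1/n$, we have $\langle1,k\rangle\le C/s$. These terms contribute at most $CAf^\pm/s-2A\langle\kappa,k\rangle$.

*(iii) Diffusion.* View $\Phi_v$ as a function on $\mathbb R$. The regular part of its second derivative is at most $CAs^{-2\alpha}\langle\xi\rangle^{-2}k$. At each lattice point its second derivative has an atom of mass $-\frac2{5n}\beta'k^2v$, where $\beta'=s^{-\alpha}\langle\xi\rangle^{-1}$.

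Integrate against the tent function $n^2(1/n-|\cdot-x|)^+$. The Dirichlet condition only lowers the discrete Laplacian of a nonnegative function, so

$$\Delta_n\Phi_v\le CAs^{-2\alpha}\langle\xi\rangle^{-2}k-\tfrac25s^{-\alpha}\langle\xi\rangle^{-1}k^2v .$$

Half of the negative term absorbs the positive one unless $v\le CAs\langle\xi\rangle^{q-1}$. In that case $v^{m-1}\langle\xi\rangle^{-2}\le C(As)^{m-1}$, by (17). For $s\le1$ it follows that

$$\langle v^m,\Delta_n\Phi_v\rangle\le CA^ms^{m-1-2\alpha}(A-1)-cs^{-2-2\alpha}\langle v^{m+1},\mathbf 1_J\rangle .$$

If $\epsilon(m-1)<m-2\alpha$ and $s_0$ is small, the first term is at most $c_1A(A-1)/s$.

*(iv) Itô correction.* Put $\varsigma=\sigma_n(u)^2\mathbf 1_{\{v>0\}}$. The correction is

$$1.1\langle\varsigma,k^2\rangle-\frac{2-p}{4\Phi}\langle\varsigma,\Phi_v^2\rangle\le\Big(1.1-\frac{1.25}{1.1}\Big)\langle\varsigma,k^2\rangle\le-cs^{-2-2\alpha}\langle\varsigma,\mathbf 1_J\rangle .$$

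*Conclusion.* The set $J$ has measure at most $Cs^\alpha$. By (18) and Jensen's inequality, the negative terms in (iii) and (iv) sum to at most

$$-cs^{-2-2\alpha}\langle v^{2\gamma},\mathbf 1_J\rangle\le-\frac cs\,s^{2\gamma-1-\alpha}Y^{2\gamma}.$$

Separating the cases $Y\le s^\epsilon$ and $Y>s^\epsilon$ gives

$$AY\le As^\epsilon+2C_1s^{-2\gamma\epsilon}Y^{2\gamma}.$$

The last term is absorbed if $2\gamma\epsilon<\alpha+1-2\gamma$ and $s_0$ is small. The four terms therefore sum to at most

$$\frac As\big[-c_1(A-1)+C(f^\pm+s^\epsilon)\big]-2A\langle\kappa,k\rangle .$$

Finally, $\Phi^{p/2-1}\asymp A^{p-2}$ and

$$Z-1\le(2A-1)^p-1\le2A^{p-1}(A-1).$$

Since $c_1$ does not depend on $\epsilon$, this gives (21) for small $\epsilon$. ∎

### 6.3 Proof of Proposition 7

Assume $4\theta_*\le s_0<1$, and take $n$ large. Call a dyadic $\theta\in[\theta_n,1)$ *active* at $(t,x)$ if

$$\langle|u_{t'}|,k_{\theta,x}\rangle\ge\theta^{-\epsilon}\quad\text{for some }t'\in[t-\theta,t].$$

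Let $R(t,x)$ be the largest active scale, or $0$ if there is none. For $t\le\tau$ we have $R(t,x)<\theta_*$. We bound the annihilation according to the value of $R$.

*Step 1: boxes and stopping times.* For dyadic $\theta\in[\theta_n,\theta_*]$, cover $[0,T]\times[0,1]$ by a grid of at most $C\theta^{-1-\alpha}$ boxes

$$Q=[t_Q,t_Q+\theta)\times[y,y+\theta^\alpha).$$

Attach to $Q$ the apex $(t_Q+2\theta,y)$. Start its processes at the time $t_0$ at which $s=4\theta_*$. Only the event $\{t_0\le\tau\}$ matters, and all expectations for this box are restricted to it. On this event $A^\pm(t_0)\le2$.

Let $S$ be the first time after $t_0$ at which $\max(A^+,A^-)\ge2C_1s^{-\epsilon}$, capped at $t_Q+\theta$. Lemma 8 applies on $[t_0,S]$. Let $S'$ be the first time in $[t_Q-\theta,t_Q+\theta]$ at which $A^+A^-\ge\theta^{-\epsilon}/C_1$, or $\infty$ if there is none. For $(t,x)\in Q$ with $t\le\tau$, we claim that

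$$R(t,x)\le\theta\ \Longrightarrow\ t\le S,\qquad R(t,x)=\theta\ \Longrightarrow\ S'\le t. \tag{22}$$

For the first implication, let $t'\in[t_0,t]$ and $s'=t_Q+2\theta-t'>\theta$. Choose a dyadic $\theta'\in[s',2s')$. This scale is inactive at $(t,x)$, and $t-t'\le\theta'$. So (20) gives $A^\pm(t')<2C_1(s')^{-\epsilon}$. The second implication follows from (20) and $A^+A^-\ge\langle|u|,k\rangle$.

*Step 2: activation is rare.* Take $p=3/4$. The martingale parts of $Z^+$ and $Z^-$ are orthogonal. By (21), for a large constant $K$ the process

$$G=Z^+Z^-+K(Z^++Z^-)$$

has drift at most $s^{-1}(C-\epsilon G)$ on $[t_0,S]$. Thus $s^{-\epsilon}G$ has drift at most $Cs^{-1-\epsilon}$. Optional stopping at $S'\wedge S$ gives

$$\mathbb E\big[(A^+A^-)^{3/4}(S');\,S'\le S\big]\le C,$$

since $s\asymp\theta$ at time $S'$. At that time $A^+A^-\ge\theta^{-\epsilon}/C_1$. Therefore

$$\mathbb E\big[(A^+A^-)^{1/2}(S');\,S'\le S\big]\le C\theta^{\epsilon/4}. \tag{23}$$

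*Step 3: annihilation after activation.* Now take $p=1/2$. Since $\sqrt{A^-/A^+}+\sqrt{A^+/A^-}\ge2$, Lemma 8 bounds the drift of $Z^+Z^-$ on $[S',S]$ by

$$C\theta^{-1}Z^+Z^--c\langle\kappa,k\rangle .$$

This interval has length at most $2\theta$. Apply optional stopping to $e^{-C(t-S')/\theta}Z^+Z^-$ and use (23):

$$\mathbb E\Big[\int_{S'}^S\langle\kappa,k\rangle\,dt;\,S'\le S\Big]\le C\theta^{\epsilon/4}.$$

On $Q$ we have $k\ge c\theta^{-1-\alpha}$. Using (22), and summing over boxes and then over dyadic scales, we obtain

$$\mathbb E\int_0^\tau\langle\kappa,\mathbf 1_{\{R>0\}}\rangle\,dt\le C\theta_*^{\epsilon/4}. \tag{24}$$

*Step 4: points with no active scale.* Use the boxes with $\theta=\theta_n$, and take $p=3/4$. On $[t_0,S]$, the drift of the nonnegative process $s^{-2\epsilon}(Z^\pm-1)$ is at most

$$Cs^{-1-2\epsilon}(f^\pm+s^\epsilon)-cs^{-7\epsilon/4}\langle\kappa,k\rangle .$$

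Hence, for either choice of sign,

$$\mathbb E\int_{t_Q\wedge S}^S\langle\kappa,k\rangle\,dt\le C\theta^{7\epsilon/4}\Big(\theta_*^{-2\epsilon}+\theta^{-\epsilon}+\int_\theta^1f^\pm(t_Q+2\theta-s)\,\frac{ds}{s^{1+2\epsilon}}\Big).$$

Suppose $f$ does not switch sign while $s\le\sqrt\theta$. Choose the sign for which $f^\pm$ vanishes there. The integral is then at most $C\theta^{-\epsilon}$, so the right side tends to zero as $n\to\infty$, uniformly over such boxes.

The remaining boxes form a proportion $O(\theta^{1/4})$ of the grid, because switches are $\theta^{1/4}$ apart. For these boxes the right side is $O(\theta^{-\epsilon/4})$. Since $\epsilon<1$, summing over all boxes and using (22) gives

$$\mathbb E\int_0^\tau\langle\kappa,\mathbf 1_{\{R=0\}}\rangle\,dt\longrightarrow0 .$$

Together with (24), this proves Proposition 7 and hence Theorem 3. ∎
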